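\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\Base}{Base}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Limit points of dynamical degrees]
{Limit points of dynamical degrees via interlacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find, for every $k$, the least element of the $k$th derived set of the set of dynamical degrees of birational maps of the complex projective plane. It is $(m+\sqrt{m^2+4})/2$ when $k=2m\ge2$, and $m$ when $k=2m-1\ge3$. In particular, the dynamical degrees below an integer $d\ge2$ have order type $\omega^{2d-1}$. We first prove the best possible lower bound for the dynamical degree of a loxodromic map in terms of its dynamical number of base points. We then show that the $k$th derived set consists of the dynamical degrees of the loxodromic maps for which this number is at least $k$.
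\end{abstract}

\maketitle

\section{Introduction}

The \emph{dynamical degree} and the \emph{dynamical number of base points} of a birational map $f$ of the projective plane are
\[
\lambda(f)=\lim_{n\to\infty}(\deg f^n)^{1/n}
\qquad\text{and}\qquad
\mu(f)=\lim_{n\to\infty}\frac{\bb(f^n)}{n}\,,
\]
where $\bb$ counts base points, including infinitely near ones. Both are invariant under birational conjugation. The map is \emph{loxodromic} if $\lambda(f)>1$. We write $\Lambda$ for the set of dynamical degrees of loxodromic maps of the complex plane, and $\Lambda^{(k)}$ for its $k$th derived set: $\Lambda^{(0)}=\Lambda$, and $\Lambda^{(k+1)}$ is the set of limit points of $\Lambda^{(k)}$.

Diller and Favre \cite{DF} showed that $\Lambda$ consists of Pisot numbers and Salem numbers. Blanc and Cantat \cite{BC} proved that it is closed and well ordered, and compared it with the set of volumes of hyperbolic $3$-manifolds. Its least element is Lehmer's number \cite{McM,BC}. Bot \cite{Bot} then showed that its order type is $\omega^\omega$, using de Jonqui\`eres maps to produce limit points of every finite order. This leaves the problem of locating the set on the real line. Where does the first limit point of order $k$ lie? Equivalently, what is the $\omega^k$th dynamical degree?

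In this paper we answer this question for all $k$. Let $\beta_1=1.3247\ldots$ be the real root of $z^3-z-1$, and put
\begin{equation}\label{E:beta}
\beta_{2m}=\frac{m+\sqrt{m^2+4}}{2}\quad(m\ge1)\,,\qquad
\beta_{2m-1}=m\quad(m\ge2)\,.
\end{equation}
The sequence $(\beta_k)$ is strictly increasing. We prove that a loxodromic map, over any algebraically closed field, satisfies
\begin{equation}\label{E:main}
\lambda(f)\ge\beta_{\mu(f)}
\end{equation}
whenever $\mu(f)\ge1$ (Theorem \ref{T:inequality}). We next show that $\Lambda^{(k)}$ is the set of those $\lambda(f)>1$ with $\mu(f)\ge k$ (Theorem \ref{T:derived}). Together with some examples, these results show that \eqref{E:main} is sharp for every value of $\mu(f)$, and that
\[
\min\Lambda^{(k)}=\beta_k\qquad(k\ge1)
\]
(Theorem \ref{T:least}).

The invariant $\mu$ is due to Blanc and D\'eserti \cite{BD}. They proved that it is an integer, and that it vanishes just when $f$ is conjugate to an automorphism of a projective surface. For maps with linear degree growth they showed that $\mu(f)/2$ is the least rate of growth in the conjugacy class. Our inequality gives the loxodromic counterpart $\lambda(f)-1/\lambda(f)\ge\mu(f)/2$. The best earlier estimate that we know comes from \cite[Theorem C]{BC}, by which $f$ is conjugate to a map of degree $O(\lambda(f)^5)$. As a map of degree $d$ has at most $2d-1$ base points, this gives a lower bound for $\lambda(f)$ of order $\mu(f)^{1/5}$.

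The paper is arranged as follows. In \S\ref{S:chains} we express $\mu(f)$ as the number of orbits in each of two orthogonal families of vectors in a Lorentzian lattice. In \S\ref{S:interlacing} we show that the two families are interleaved in a definite order, apart from ties of a very special kind. Section \ref{S:bounds} deduces \eqref{E:main}, by one argument when there is a large tie and by another when there is not. The derived sets are described in \S\ref{S:derived}, and their least elements are found in \S\ref{S:least}. We close in \S\ref{S:Pisot} by comparing $\Lambda$ with the set of all Pisot numbers.

\section{Chains of base points}\label{S:chains}

\subsection{Moving to the lattice}
The material here is standard; see \cite{Ca} and \cite[\S\S4--5]{BC}. Fix an algebraically closed field, and let $\B$ be the set of points of the plane, proper or infinitely near. The \emph{Picard--Manin lattice} is
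\[
L=\Z e_0\oplus\bigoplus_{p\in\B}\Z e_p\,,
\]
where the basis is orthogonal, $e_0\cdot e_0=1$ and $e_p\cdot e_p=-1$. A vector $r$ with $r\cdot r=-2$ defines the reflection $z\mapsto z+(z\cdot r)r$. For a finite set $F\subset\B$, the \emph{Weyl group} $W_F$ is generated by the reflections in the vectors $e_p-e_q$ and $e_0-e_p-e_q-e_{q'}$, for distinct $p,q,q'\in F$. The groups $W_F$ and all the permutations of $\B$ together generate a group $W_\infty$. Each of its elements is the product of an element of some $W_F$ and a permutation.

For $g\in W_\infty$ put
\[
\deg g=ge_0\cdot e_0\,,\qquad \Base(g)=\{p\in\B: ge_p\cdot e_0\ne0\}\,,\qquad \bb(g)=|\Base(g)|\,,
\]
and define $\lambda(g)$ and $\mu(g)$ as for maps. There is a homomorphism $f\mapsto f_\bullet$ from the group of birational maps to $W_\infty$, and it preserves degrees and base points.

Let $\widehat L$ be the space of real square-summable combinations of the basis vectors, and let
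\[
C=\{z\in\widehat L: z\cdot z\ge0,\ z\cdot e_0>0\}\,.
\]
Two vectors of $C$ have non-negative product, and the product is zero only if they are proportional and isotropic. On a negative definite subspace we write $\langle z,z'\rangle=-z\cdot z'$ and $\|z\|^2=\langle z,z\rangle$.

Suppose that $g$ is loxodromic, and put $\lambda=\lambda(g)$. There are then isotropic vectors $\theta_\pm\in C$ with $g\theta_\pm=\lambda^{\pm1}\theta_\pm$ and $\theta_+\cdot\theta_-=1$. Their orthogonal complement $E$ is a Hilbert space, on which $g$ acts orthogonally. In particular, the multiples of $\theta_\pm$ are the only eigenvectors whose eigenvalues do not have modulus $1$. Scale $\theta_\pm$ so that $e_0=\xi(\theta_++\theta_-)+z_0$, with $\xi>0$ and $z_0\in E$. Then $\|z_0\|^2=2\xi^2-1$, and
\[
\deg g=\xi^2(\lambda+\lambda^{-1})-\langle z_0,gz_0\rangle\ge\xi^2(\lambda+\lambda^{-1}-2)\,.
\]
Hence
\begin{equation}\label{E:R}
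\|z_0\|^2\le R(g):=\frac{2\deg g}{\lambda+\lambda^{-1}-2}\,.
\end{equation}

\subsection{Orbit data}\label{SS:data}
Let $g\in W_\infty$. If $p\notin\Base(g)$, then $ge_p$ has square $-1$ and is orthogonal to $e_0$, so it equals $\pm e_q$ for some $q$. The sign is positive, because $W_\infty$ preserves the linear form given by $e_0\mapsto3$, $e_p\mapsto1$. We thus have a bijection
\[
\varphi:\B\setminus\Base(g)\longrightarrow\B\setminus\Base(g^{-1})\,,\qquad ge_p=e_{\varphi(p)}\,.
\]
It follows that $g$ maps the span of $e_0$ and the $e_p$ with $p\in\Base(g)$ onto the span of $e_0$ and the $e_q$ with $q\in\Base(g^{-1})$. In particular, $\bb(g)=\bb(g^{-1})$, and this is the number of $e_q$ that occur in $ge_0$. We call the matrix of this finite-dimensional isometry the \emph{matrix of $g$}. Its entries are at most $\deg g$ in modulus.

Start at a point of $\Base(g^{-1})$, and apply $\varphi$ repeatedly. If we reach $\Base(g)$, possibly after no steps, then the points visited form a \emph{finite chain}, whose \emph{length} is the number of steps. Otherwise they form an infinite \emph{out-chain}. Each point of $\Base(g)$ that does not end a finite chain ends an infinite \emph{in-chain}, traced backwards by $\varphi^{-1}$. The chains are disjoint, and there are as many out-chains as in-chains.

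The matrix, together with the ends and lengths of the finite chains, constitutes the \emph{orbit data} of $g$ (compare \cite{BK,U}). Up to relabelling, these data determine $g$ on the invariant sublattice spanned by $e_0$ and the chains. They therefore determine all the numbers $\deg g^n$ and $\bb(g^n)$. By composing $g$ with a permutation that fixes $\Base(g^{-1})$ pointwise, we can keep the matrix and replace $\varphi$ by any other bijection between the same two sets.

\subsection{Essential orbits}
If $p$ lies on an out-chain, then we call $\{g^ne_p:n\in\Z\}$ an \emph{out-orbit}. The vectors of all the out-orbits, taken together, are pairwise orthogonal: a high power of $g$ takes any two of them to distinct basis vectors. The same holds for the \emph{in-orbits}, which are defined similarly. An orbit of either kind is \emph{trivial} if all but finitely many of its vectors are orthogonal to $e_0$, and is \emph{essential} otherwise. A trivial orbit consists of basis vectors at both ends, so it is both an out-orbit and an in-orbit.

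Part (b) of the next lemma is a form of \cite[Proposition 3.3]{BD}.

\begin{lemma}\label{L:orbits}
Let $g\in W_\infty$ be loxodromic.
\begin{itemize}
\item[(a)] Let $u$ lie in an out-orbit. Then $u\cdot\theta_-=0$, and the orbit is essential if and only if $u\cdot\theta_+\ne0$. If it is essential, then $|g^{-n}u\cdot e_0|\to\infty$ as $n\to\infty$. If it is trivial, then $(g^nu\cdot e_0)^2\le R(g)$ for all $n\in\Z$. The same holds for in-orbits, with $g$ and $\theta_\pm$ replaced by $g^{-1}$ and $\theta_\mp$.
\item[(b)] There are exactly $\mu(g)$ essential out-orbits, and exactly $\mu(g)$ essential in-orbits.
\end{itemize}
\end{lemma}

\begin{proof}
For large $n$ the vector $g^nu$ is a basis vector, so $g^nu\cdot\theta_-=\lambda^n(u\cdot\theta_-)$ stays bounded. Hence $u\cdot\theta_-=0$, and $u=\alpha\theta_-+u'$ with $\alpha=u\cdot\theta_+$ and $u'\in E$. The vectors $g^nu'$ are orthonormal, and
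\[
g^nu\cdot e_0=\alpha\xi\lambda^{-n}-\langle g^nu',z_0\rangle\,.
\]
The last term is at most $\|z_0\|$ in modulus, and tends to $0$ as $|n|\to\infty$. Since the left side is an integer, (a) follows, using \eqref{E:R}.

For (b), count the points $p$ with $g^{-n}e_p\cdot e_0\ne0$, for $n>0$. They all lie on finite chains or out-chains. An out-chain contributes $n+O(1)$ of them if its orbit is essential, and every other chain contributes $O(1)$. This deals with out-orbits. For in-orbits, replace $g$ by $g^{-1}$.
\end{proof}

\section{Interlacing orbits}\label{S:interlacing}

In this section and the next, $g\in W_\infty$ is loxodromic, and
\[
\lambda=\lambda(g)\,,\qquad N=\mu(g)\ge2\,,\qquad m=\lceil N/2\rceil\,.
\]
Let $U$ be the union of the $N$ essential out-orbits, and $V$ the union of the $N$ essential in-orbits. After changing the signs of whole orbits if need be, we can write each $u\in U$ and $v\in V$ as
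\[
u=\alpha\theta_-+u'\,,\qquad v=\gamma\theta_++v'\,,\qquad \alpha,\gamma>0\,.
\]
The vectors $u'$ form an orthonormal family in $E$, and so do the vectors $v'$. The integer $u\cdot v=\alpha\gamma-\langle u',v'\rangle$ exceeds $-1$, and so is non-negative. We say that $u$ \emph{meets} $v$ if $u\cdot v\ge1$, and we put
\[
\Gamma(u)=\{v\in V: u\text{ meets }v\}\,.
\]
Note that $u\cdot g^nv$ tends to infinity with $n$. It vanishes when $-n$ is large, since $u$ involves only finitely many basis vectors.

Suppose that $u$ meets $v$, and let $y=u+v$. Then $y\cdot y=2(u\cdot v-1)\ge0$ and $y\cdot\theta_\pm>0$, so that $y\in C$. Moreover
\begin{equation}\label{E:positive}
y\cdot g^ry>0\qquad(r\ne0)\,,
\end{equation}
since a relation $g^ry=cy$ would give both $c=\lambda^{-r}$ and $c=\lambda^r$, on taking products with $\theta_+$ and $\theta_-$. We shall also use the identity
\begin{equation}\label{E:cross}
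(u+v)\cdot(\tilde u+\tilde v)=u\cdot\tilde v+\tilde u\cdot v\,,
\end{equation}
valid for distinct $u,\tilde u\in U$ and distinct $v,\tilde v\in V$.

\begin{lemma}\label{L:order}
Let $u,\tilde u\in U$.
\begin{itemize}
\item[(a)] If $u$ meets $v$, then $u$ meets $gv$. Hence $\Gamma(u)$ and $\Gamma(\tilde u)$ differ by a finite set, and $\Gamma(gu)=g\Gamma(u)$ is obtained from $\Gamma(u)$ by removing $N$ elements.
\item[(b)] Suppose that neither of $\Gamma(u)$, $\Gamma(\tilde u)$ contains the other. Then $\Gamma(u)\setminus\Gamma(\tilde u)$ has a single element $v$, and $\Gamma(\tilde u)\setminus\Gamma(u)$ has a single element $\tilde v$. The vectors $u+v$ and $\tilde u+\tilde v$ are proportional and isotropic.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), let $v$ be the first vector of its orbit that $u$ meets, and let $y=u+v$. For $r\ge1$, \eqref{E:positive} and \eqref{E:cross} give
\[
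0<y\cdot g^ry=u\cdot g^rv+u\cdot g^{-r}v=u\cdot g^rv\,.
\]
Thus $u$ meets all the later vectors of the orbit.

For (b), take any $v$ and $\tilde v$ in the two differences. The product \eqref{E:cross} is zero, so $u+v$ and $\tilde u+\tilde v$ are proportional and isotropic. If $v_1$ is another choice for $v$, then $u+v_1=c(u+v)$ for some $c$. The product with $\theta_+$ gives $c=1$, so $v_1=v$. The same applies to $\tilde v$.
\end{proof}

Here is a picture to keep in mind. If the sets $\Gamma(u)$ were nested, we could place $U$ and $V$ along a line so that $u$ meets $v$ just when $v$ lies to the left of $u$, with $g$ acting as a translation. Dividing by $g$ would leave two sets of $N$ points on a circle. When these interlace perfectly, one period of the relation `meets' is a triangular array. Lemma \ref{L:order}(b) describes the only way in which the ordering can break down, and we give it a name.

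A \emph{bundle of size $s$}, for $s\ge2$, is a set of pairs $(u_1,v_1),\dots,(u_s,v_s)$ in $U\times V$ such that:
\begin{itemize}
\item the $u_i$ are distinct, and the $v_i$ are distinct;
\item each $u_i$ meets $v_i$;
\item the vectors $u_i+v_i$ are all proportional and isotropic.
\end{itemize}
Numerically, the pairs behave like the singular fibres of a conic bundle.

\begin{lemma}\label{L:bundle}
In a bundle, $u_i\cdot v_i=1$, and $u_i\cdot g^{-r}v_i=0$ for all $r\ge1$.
\end{lemma}

\begin{proof}
The first assertion says that $u_i+v_i$ is isotropic. Take $j\ne i$. By \eqref{E:cross}, $u_i\cdot v_j=u_j\cdot v_i=0$. Suppose that $u_i$ meets $v=g^{-r}v_i$. Then $v\ne v_i,v_j$, so $u_j\cdot v=(u_j+v_j)\cdot v$ is a positive multiple of $(u_i+v_i)\cdot v=u_i\cdot v$. Thus $u_j$ meets $v$. By Lemma \ref{L:order}(a) it meets $v_i$, which is false.
\end{proof}

\section{Lower bounds via interlacing}\label{S:bounds}

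Call a bundle \emph{large} if its size $s$ satisfies $3s>2m$. We shall show that $\lambda\ge\beta_N$, first when there is a large bundle and then when there is none.

\subsection{A sum of quotients}
Put $a=1/\lambda$. For an orthogonal operator $D$ on a real Hilbert space, and a vector $\zeta$, define
\[
P(\zeta)=\bigl\langle\zeta,(\lambda+D)(\lambda-D)^{-1}\zeta\bigr\rangle
=(1-a^2)\bigl\|(1-aD)^{-1}\zeta\bigr\|^2
=\sum_{r\in\Z}a^{|r|}\langle\zeta,D^r\zeta\rangle\,.
\]
This is additive over $D$-invariant orthogonal decompositions. In finite dimensions the first expression is a rational function of $\lambda$ whose zeros and poles interlace on the unit circle. McKee and Smyth \cite{MS} construct Salem and Pisot numbers as solutions of equations in which such quotients, and limits of them, are added together. We shall find an equation of this kind for $\lambda$, with one summand for each essential in-orbit, and bound the summands separately.

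\begin{lemma}\label{L:P}
\begin{itemize}
\item[(a)] If $\|\zeta\|\ge1$, then $P(\zeta)\ge1-2a$.
\item[(b)] Suppose that the vectors $D^rw$, for $r\in\Z$, are orthonormal, and that $\zeta=\sum t_rD^rw$ with integer coefficients. Then $P(\zeta)=1$ if $\|\zeta\|=1$, and $P(\zeta)\ge2-2a$ if $\|\zeta\|>1$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), we have $P(\zeta)\ge(1-a^2)/(1+a)^2\ge1-2a$.

In (b), $P(\zeta)=\sum_{r,r'}t_rt_{r'}a^{|r-r'|}$, and the claims are clear if only one $t_r$ is non-zero. Otherwise let $r_0<r_1$ be the extreme indices with $t_r\ne0$. Break $\Z$ into blocks by cutting each link $\{r,r+1\}$ independently, with probability $1-a$. Then $r$ and $r'$ share a block with probability $a^{|r-r'|}$, so $P(\zeta)$ is the expected sum of the squares of the block sums of the $t_r$. If the link after $r_0$ is cut, then some block has sum $t_{r_0}$. If the link before $r_1$ is cut, then some block has sum $t_{r_1}$. When both events occur the two blocks are different. Hence $P(\zeta)\ge2(1-a)$.
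\end{proof}

\begin{proposition}\label{P:large}
If there is a large bundle, then $\lambda\ge\beta_N$.
\end{proposition}

\begin{proof}
Let the bundle have size $s$. Write $u_i+v_i=c_iy$, where $y\in L\cap C$ is primitive and the $c_i$ are positive integers. By \eqref{E:positive}, $\nu=y\cdot gy$ is a positive integer. The orthogonal complement $M$ of $y$ and $gy$ in $\widehat L$ is a Hilbert space, and the projection onto it is
\[
\pr z=z-\frac{z\cdot gy}{\nu}\,y-\frac{z\cdot y}{\nu}\,gy\,.
\]
For $z\in M$, put
\[
Dz=\pr(gz)=gz-\frac{gz\cdot y}{\nu}\,gy\,.
\]
Since $gy$ is isotropic and orthogonal to $gz$, the operator $D$ is an isometry. It has the inverse $z\mapsto\pr(g^{-1}z)$. Let $\tau=-\pr(g^{-1}y)$, so that
\[
g^{-1}y=\frac{y\cdot g^2y}{\nu}\,y+gy-\tau\,.
\]
Taking the square of this vector, and its product with $z\in M$, we get
\begin{equation}\label{E:tau}
\|\tau\|^2=2\,y\cdot g^2y\,,\qquad \langle\tau,z\rangle=gz\cdot y\,.
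\end{equation}

As $\theta_+\cdot gy=a(\theta_+\cdot y)\ne0$, some multiple of $\theta_+$ has the form $\theta=ay+gy+z$ with $z\in M$. Projecting the equation $g^{-1}\theta=a\theta$ gives $D^{-1}z-a\tau=az$, that is, $z=aD(1-aD)^{-1}\tau$. Since $\theta$ is isotropic, $\|z\|^2=2a\nu$. Therefore
\begin{equation}\label{E:lambda}
2\nu\lambda=\bigl\|(1-aD)^{-1}\tau\bigr\|^2\,,\qquad\text{or equivalently}\qquad 2\nu(\lambda-a)=P(\tau)\,.
\end{equation}

We now decompose $\tau$. For $v\in V$, the product $g^rv\cdot y$ vanishes when $-r$ is large, and tends to infinity with $r$. So the $j$th essential in-orbit contains a unique vector $w_j$ such that
\[
g^{-r}w_j\cdot y=0\quad(r\ge0)\,,\qquad gw_j\cdot y\ne0\,.
\]
For $r\ge0$ the vector $g^{-r}w_j$ lies in $M$, and equals $D^{-r}w_j$. It follows that the vectors $D^rw_j$, for $r\in\Z$ and $1\le j\le N$, are orthonormal. Put $t_{j,r}=\langle\tau,D^rw_j\rangle$. By \eqref{E:tau}, $t_{j,r}=0$ for $r<0$, while $t_{j,0}$ is a non-zero integer. Write
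\[
\tau=\tau_0+\tau_1+\dots+\tau_N\,,\qquad \tau_j=\sum_{r\ge0}t_{j,r}D^rw_j\quad(1\le j\le N)\,,
\]
where $\tau_0$ is orthogonal to all the $D^rw_j$.

The bundle determines $s$ of these terms. By Lemma \ref{L:bundle}, both $g^{-r}v_i$ and $g^ru_i$ are orthogonal to $u_i+v_i$, and so to $y$, for all $r\ge0$. The same lemma gives
\[
c_i^2\nu=(u_i+v_i)\cdot(gu_i+gv_i)=u_i\cdot gv_i=c_i(y\cdot gv_i)\,.
\]
Thus $v_i$ is the chosen vector in its orbit. We may therefore number the orbits so that $w_i=v_i$ for $1\le i\le s$, and then $t_{i,0}=c_i\nu$. Also $Dv_i=gv_i-c_igy=-gu_i$, whence $D^rv_i=-g^ru_i$ for $r\ge1$. By \eqref{E:tau}, $t_{i,r}=0$ for $r\ge1$. So
\begin{equation}\label{E:taui}
\tau_i=c_i\nu\,w_i\qquad(1\le i\le s)\,.
\end{equation}

Suppose first that $\nu\ge2$. We have $\langle(1-aD)^{-1}\tau,w_j\rangle=t_{j,0}$, so \eqref{E:lambda} and Bessel's inequality give
\[
\lambda\ge\frac{s\nu}{2}+\frac{N-s}{2\nu}\ge\frac{N+3s}{4}\,.
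\]
For the second step, note that $N-s<2s$, so that the middle expression increases for $\nu\ge2$. If $N=2m-1$, then $\lambda\ge m$, because $3s\ge2m+1$. If $N=2m$, then $\lambda\ge m+(3s-2m)/4$. Here $3s-2m$ is at least $4$, $2$, $3$ for $m=1$, $2$, $3$ respectively, and is at least $1$ for $m\ge4$. In every case $\lambda\ge m+1/m>m+1/\beta_N=\beta_N$.

Now suppose that $\nu=1$. Then $\pr$ maps $L$ into itself, so all the $t_{j,r}$ are integers. Equation \eqref{E:lambda} becomes
\begin{equation}\label{E:sum}
2(\lambda-a)=P(\tau_0)+P(\tau_1)+\dots+P(\tau_N)\,.
\end{equation}
All the terms are non-negative, and $P(\tau_i)=c_i^2$ for $1\le i\le s$, by \eqref{E:taui}. If $N=2$, this gives $\lambda-1/\lambda\ge1$, as required. So let $N\ge3$.

Suppose that $\|\tau_j\|>1$ for some $j\ge1$. If $j\le s$ then $P(\tau_j)\ge4$, and if $j>s$ then $P(\tau_1)+P(\tau_2)+P(\tau_j)\ge4-2a$, by Lemma \ref{L:P}(b). Either way $\lambda\ge2$. But then $2-2a\ge1$, so each of $P(\tau_1),\dots,P(\tau_N)$ is at least $1$. Now \eqref{E:sum} gives $2(\lambda-a)\ge N-1+2-2a$, so that $\lambda\ge(N+1)/2\ge\beta_N$.

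In the remaining case $\|\tau_j\|=1$ for all $j\ge1$, and $2(\lambda-a)=N+P(\tau_0)$. If $N=2m$, then $\lambda-1/\lambda\ge m$, which says that $\lambda\ge\beta_N$. If $N=2m-1$, then $\|\tau_0\|^2=\|\tau\|^2-N$ is an odd integer, by \eqref{E:tau}. Lemma \ref{L:P}(a) gives $P(\tau_0)\ge1-2a$, and so $\lambda\ge m$.
\end{proof}

\subsection{Cutting the circle}
Without a large bundle, we use the order described in \S\ref{S:interlacing}. The next lemma turns one period of it into a bound for $\lambda$.

\begin{lemma}\label{L:norm}
Let $u_1,\dots,u_N\in U$ lie in distinct orbits, and let $B\subset V$ be disjoint from every $\Gamma(gu_i)$. Then the eigenvalues of the matrix $G$ with entries
\[
G_{ij}=\sum_{v\in B}(u_i\cdot v)(u_j\cdot v)
\]
are at most $\lambda^2$.
\end{lemma}

\begin{proof}
The sums are finite, by Lemma \ref{L:order}(a). Let $x\in\mathbb{R}^N$ be a unit vector, and put
\[
u=\sum_{i=1}^Nx_iu_i\,,\qquad z=u-(\lambda^2-1)\sum_{r\ge1}\lambda^{-r}g^ru\,.
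\]
Then $z\cdot\theta_-=0$. Since $g^ru\cdot\theta_+=\lambda^{-r}(u\cdot\theta_+)$, we also have $z\cdot\theta_+=0$. So $z\in E$. The vectors $g^ru$ are pairwise orthogonal, each with square $-1$, so $\|z\|^2=1+(\lambda^2-1)=\lambda^2$. For $v\in B$ and $r\ge1$ we have $g^ru\cdot v=0$, because $\Gamma(g^ru_i)\subset\Gamma(gu_i)$. Thus $u\cdot v=z\cdot v=-\langle z,v'\rangle$, and
\[
x^{\mathsf T}Gx=\sum_{v\in B}\langle z,v'\rangle^2\le\lambda^2\,.\qedhere
\]
\end{proof}

We shall compare $G$ with a model, in which $\mathbf 1$ denotes a block of ones.

\begin{lemma}\label{L:model}
Let $N=k_1+s+k_2$, where $k_1,k_2\ge0$ and $k_1<m\le k_1+s$. Suppose that $s=1$ or $3s\le2m$. Then the matrix
\[
K=\begin{pmatrix}I_{k_1}&0&0\\ \mathbf 1&I_s&0\\ \mathbf 1&\mathbf 1&I_{k_2}\end{pmatrix}
\]
has operator norm at least $\beta_N$.
\end{lemma}

\begin{proof}
On the vectors that are constant on each of the three blocks, $K$ acts, in an orthonormal basis, as
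\[
K_3=\begin{pmatrix}1&0&0\\ \sqrt{k_1s}&1&0\\ \sqrt{k_1k_2}&\sqrt{sk_2}&1\end{pmatrix}.
\]
(An empty block merely gives $K_3$ an extra singular value $1$.) With $T=k_1s+sk_2+k_1k_2$, the characteristic polynomial of $K_3K_3^{\mathsf T}$ is
\[
(X-1)^3-TX(X-1)+k_1k_2\,s(s-2)X\,.
\]
It is enough to show that this is non-positive at $X=\beta^2$, where $\beta=\beta_N$. That is, we need
\begin{equation}\label{E:need}
(\beta^2-1)\bigl(T-(\beta-1/\beta)^2\bigr)\ge k_1k_2\,s(s-2)\,.
\end{equation}
Put $r=m-s$.

Let $N=2m$. Then $r\ge0$, and $\delta=(m-k_1)(m-k_2)\ge0$. We find that $k_1k_2=mr+\delta$ and $T=m^2+sr+\delta$. Since $\beta-1/\beta=m$ and $\beta^2-1=m\beta>m^2$, the left side of \eqref{E:need} is at least $m^2(sr+\delta)$. The right side is at most $s^2(mr+\delta)$, and $s\le m$, so \eqref{E:need} holds.

Let $N=2m-1$, so that $\beta=m\ge2$ and $r\ge1$. Now put $\delta=(m-1-k_1)(m-1-k_2)\ge0$. We find that $k_1k_2=(m-1)r+\delta$, and that
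\[
T-(m-1/m)^2=(s-1)(r-1)+\delta+1-1/m^2\,.
\]
This is positive, which settles the case $s\le2$. If $s\ge3$, then $m\ge5$ and $r\ge m/3$. Hence $r^2+2r\ge m+1$, or equivalently $(m+1)(r-1)\ge r(s-1)$. Therefore
\[
(m^2-1)(s-1)(r-1)\ge(m-1)r(s-1)^2\ge(m-1)r\,s(s-2)\,.
\]
Adding $(m^2-1)\delta\ge s(s-2)\delta$ gives \eqref{E:need}.
\end{proof}

\begin{proposition}\label{P:small}
If there is no large bundle, then $\lambda\ge\beta_N$.
\end{proposition}

\begin{proof}
Fix one of the sets $\Gamma(u)$, say $\Gamma_*$. If $A\subset V$ differs from it by a finite set, define the \emph{height} of $A$ to be $\hgt A=|A\setminus\Gamma_*|-|\Gamma_*\setminus A|$. Put $\hgt u=\hgt\Gamma(u)$. Lemma \ref{L:order} tells us three things:
\begin{itemize}
\item $\hgt g^{-1}u=\hgt u+N$;
\item if $\hgt u<\hgt\tilde u$, then $\Gamma(u)\subset\Gamma(\tilde u)$;
\item if $\hgt u=\hgt\tilde u$, then $|\Gamma(u)\setminus\Gamma(\tilde u)|\le1$.
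\end{itemize}
By the first, we can list $U$ as $(u_i)_{i\in\Z}$, with $u_{i+N}=g^{-1}u_i$ and with the heights $h_i=\hgt u_i$ non-decreasing. A \emph{level} is a maximal run of indices on which $h_i$ is constant.

Let $\Delta_i=\bigcup_{j\le i}\Gamma(u_j)$ and $H_i=\hgt\Delta_i$. (Only those $j$ in the level of $i$ are needed in the union.) The sequence $H_i-i$ has period $N$, and is non-increasing along each level. So it attains its minimum at the last index of some level. We cut the circle there, as in the cycle lemma \cite{DM}. After shifting the indices and adding a constant to all heights, we may suppose that $0$ ends a level, that $H_0=0$, and that $H_i\ge i$ for all $i$. In particular,
\begin{equation}\label{E:first}
h_i=H_{i_0}\ge i_0\,,\qquad\text{where $i_0$ is the first index in the level of $i$.}
\end{equation}

Apply Lemma \ref{L:norm} to $u_1,\dots,u_N$, with $B=V\setminus\Delta_0$. This is allowed, since $gu_i=u_{i-N}$. For $i\ge1$ the set $\Gamma(u_i)$ contains $\Delta_0$, and so has exactly $h_i$ elements in $B$. Hence, for $1\le i\le j\le N$,
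\begin{equation}\label{E:G}
G_{ij}\ge|\Gamma(u_i)\cap\Gamma(u_j)\cap B|\ge
\begin{cases}
h_i-1&\text{if $i\ne j$ and $h_i=h_j$,}\\
h_i&\text{otherwise.}
\end{cases}
\end{equation}

If $h_m\ge m+1$, then the principal submatrix of $G$ on the indices $m,\dots,N$ has all entries at least $m$, and diagonal entries at least $m+1$. So $\lambda^2\ge m(N-m+1)+1$. This exceeds $m^2$ when $N=2m-1$, and is at least $m^2+2>\beta_N^2$ when $N=2m$. We may therefore assume that $h_m\le m$.

Let $\ell$ be the last index in the level of $m$, so that $m\le\ell\le N$, and put
\[
k_1=h_m-1\,,\qquad s=\ell-k_1\,,\qquad k_2=N-\ell\,.
\]
Then $0\le k_1<m\le k_1+s$. We claim that $s=1$ or $3s\le2m$. Suppose that $s\ge2$. The set $\Delta_\ell\setminus\Gamma(u_m)$ has $H_\ell-h_m\ge s-1$ elements, so we can choose distinct $v_1,\dots,v_{s-1}$ in it. Each $v_j$ is met by some $\tilde u_j$ of height $h_m$. Then $\Gamma(\tilde u_j)$ is obtained from $\Gamma(u_m)$ by inserting $v_j$ and deleting one element $v_j^*$. In particular the $\tilde u_j$ are distinct. If $v_i^*\ne v_j^*$, then $\Gamma(\tilde u_i)\setminus\Gamma(\tilde u_j)$ would contain both $v_i$ and $v_j^*$, which is impossible. So the $v_j^*$ are all equal to one vector $v_0$. By Lemma \ref{L:order}(b), the pairs $(u_m,v_0)$ and $(\tilde u_j,v_j)$ form a bundle of size $s$. It is not large, and the claim follows.

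Let $K$ be as in Lemma \ref{L:model}. Then
\[
KK^{\mathsf T}=\begin{pmatrix}
I&\mathbf 1&\mathbf 1\\
\mathbf 1&k_1\mathbf 1+I&(k_1+1)\mathbf 1\\
\mathbf 1&(k_1+1)\mathbf 1&\ell\,\mathbf 1+I
\end{pmatrix}.
\]
By \eqref{E:first}, the level of $m$ starts no later than the index $h_m=k_1+1$, so it contains the whole of the second block. Again by \eqref{E:first}, we have $h_i\ge1$ in the first block, and $h_i\ge\ell+1$ in the third. Now \eqref{E:G} shows that $G\ge KK^{\mathsf T}$, entry by entry. (If an index of the first block lies in the level of $m$, use $h_m-1=k_1\ge1$.) The spectral radius of a non-negative matrix is monotonic in its entries, so Lemmas \ref{L:norm} and \ref{L:model} give $\lambda^2\ge\beta_N^2$.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{T:inequality}
Let $f$ be a loxodromic birational map of the plane, over an algebraically closed field. If $\mu(f)=N\ge1$, then $\lambda(f)\ge\beta_N$. In particular,
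\[
\mu(f)\le2\bigl(\lambda(f)-1/\lambda(f)\bigr)\,.
\]
\end{theorem}

\begin{proof}
For $N\ge2$, apply Propositions \ref{P:large} and \ref{P:small} to $f_\bullet$. Let $N=1$. By \cite{DF}, $\lambda(f)$ is a Pisot number or a Salem number. In the second case $f$ would be conjugate to an automorphism of a projective surface, by \cite[Theorem A]{BC}, and so would have $\mu(f)=0$. Thus $\lambda(f)$ is a Pisot number, and $\beta_1$ is the least of these \cite{Si}. The last assertion holds because $2(\beta_N-1/\beta_N)\ge N$ for all $N\ge1$.
\end{proof}

\section{All limit points via joining chains}\label{S:derived}

From now on the ground field is $\mathbb{C}$. We use the following results.

\begin{theorem}[{\cite[Theorems C and D]{BC}, \cite[Theorem 1.1]{U}}]\label{T:quoted}
\leavevmode
\begin{itemize}
\item[(a)] A loxodromic map $f$ is conjugate to a birational map of the plane of degree at most $e^{18}\lambda(f)^{345}$.
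\item[(b)] The set $\Lambda$ is well ordered, and is closed in $\mathbb{R}$.
\item[(c)] If $F$ is finite and $w\in W_F$ is loxodromic, then $\lambda(w)$ is the dynamical degree of an automorphism of a rational surface, and so lies in $\Lambda$.
\end{itemize}
\end{theorem}

Our aim in this section is the next theorem.

\begin{theorem}\label{T:derived}
For every $k\ge0$, the derived set $\Lambda^{(k)}$ is equal to each of the sets
\begin{align*}
\Lambda_k&=\{\lambda(f): f\text{ a loxodromic birational map of }\mathbb{P}^2_{\mathbb{C}},\ \mu(f)\ge k\}\,,\\
\Omega_k&=\{\lambda(g): g\in W_\infty\text{ loxodromic},\ \mu(g)\ge k\}\,.
\end{align*}
\end{theorem}

\subsection{Continuity}
The following lemma rests on a standard argument in hyperbolic geometry, which Xie \cite{X} used to prove the semicontinuity of dynamical degrees.

\begin{lemma}\label{L:continuity}
Let $g,g_1,g_2,\ldots\in W_\infty$. Suppose that for each $n$ we have $\deg g_i^n=\deg g^n$ for all large $i$. Then $\lambda(g_i)\to\lambda(g)$.
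\end{lemma}

\begin{proof}
For $h\in W_\infty$, let $d(h)=\operatorname{arccosh}(\deg h)$, the hyperbolic distance from $e_0$ to $he_0$, and write $d_j=d(h^j)$. Then $\log\lambda(h)=\lim d_j/j\le d_1$. Gromov's four-point inequality, applied to $e_0$, $h^{j-1}e_0$, $h^je_0$, $h^{j+1}e_0$, gives
\[
\max(d_{j-1},d_{j+1})\ge d_j+(d_2-d_1-c)
\]
for an absolute constant $c$. If the bracket is positive, then by induction the maximum is always $d_{j+1}$. So in all cases $\log\lambda(h)\ge d_2-d_1-c$. Taking $h=g_i^n$, we get
\[
\frac{d(g^{2n})-d(g^n)-c}{n}\le\log\lambda(g_i)\le\frac{d(g^n)}{n}
\]
for all large $i$. Both bounds tend to $\log\lambda(g)$ as $n\to\infty$.
\end{proof}

\subsection{Joining two chains}
Let $g\in W_\infty$. Take a point $p$ of an out-chain, other than its first point, and a point $q$ of an in-chain. Let $\sigma$ be the transposition of $p$ and $q$. Then $\sigma g$ has the same matrix as $g$. The two chosen chains are replaced by one finite chain, which follows the out-chain up to the point before $p$, and then follows the in-chain from $q$. All other chains are unchanged. We say that $\sigma g$ is obtained by \emph{joining} the two chains.

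Suppose that each $g_i$ is obtained from $g$ by some joinings, and that the points used recede to infinity along their chains as $i\to\infty$. We then say that the joinings are made \emph{far out}. Each $g^ne_0$ involves only finitely many basis vectors, so for fixed $n\ge0$ and large $i$ we have
\begin{equation}\label{E:farout}
g_i^ne_0=g^ne_0\,,\qquad\deg g_i^n=\deg g^n\,,\qquad\bb(g_i^n)=\bb(g^n)\,.
\end{equation}
By Lemma \ref{L:continuity}, $\lambda(g_i)\to\lambda(g)$. This is a lattice version of Salem's approximation of Pisot numbers by Salem numbers \cite{Sa}.

\begin{lemma}\label{L:join}
Let $h=\sigma g$ be obtained by one joining, and suppose that $g$ and $h$ are both loxodromic.
\begin{itemize}
\item[(a)] If either of the two chains has a trivial orbit, then $\lambda(h)=\lambda(g)$ and $\mu(h)=\mu(g)$.
\item[(b)] If both orbits are essential, then $\lambda(h)\ne\lambda(g)$ and $\mu(h)\le\mu(g)-1$.
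\end{itemize}
\end{lemma}

\begin{proof}
The transposition $\sigma$ is the reflection in $r=e_p-e_q$. Let $\lambda$ and $\theta_\pm$ belong to $g$. By Lemma \ref{L:orbits}, $r\cdot\theta_+=e_p\cdot\theta_+$ and $r\cdot\theta_-=-e_q\cdot\theta_-$.

If the out-orbit is trivial, then $r\cdot\theta_+=0$, so $h\theta_+=\lambda\theta_+$. Thus $\lambda(h)=\lambda$. The other out-chains are tested against the same vector $\theta_+$ for $h$ as for $g$, so $\mu(h)=\mu(g)$ by Lemma \ref{L:orbits}. If the in-orbit is trivial, use $\theta_-$ and the in-chains instead.

Now suppose that both orbits are essential, so that $r\cdot\theta_\pm\ne0$. If $h\theta=\lambda\theta$, then $g\theta=\lambda\theta+\lambda(\theta\cdot r)r$. Take the product with $\theta_-$. Since $g\theta\cdot\theta_-=\lambda(\theta\cdot\theta_-)$, we get $\theta\cdot r=0$. So $g\theta=\lambda\theta$, and $\theta$ is a multiple of $\theta_+$ that is orthogonal to $r$. Hence $\theta=0$, and $\lambda(h)\ne\lambda$.

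Finally, a trivial out-orbit of $g$ is also an in-orbit, so in case (b) it is orthogonal to both $e_p$ and $e_q$. It is therefore a trivial out-orbit of $h$ as well. As one essential out-chain has been lost, $\mu(h)\le\mu(g)-1$.
\end{proof}

\subsection{The two inclusions}

\begin{proposition}\label{P:up}
Every limit point of $\Lambda_k$ lies in $\Lambda_{k+1}$.
\end{proposition}

\begin{proof}
Take loxodromic maps $f_i$ with $\mu(f_i)\ge k$, whose dynamical degrees are distinct and converge to $\lambda$. By Theorem \ref{T:quoted} we have $\lambda>1$, and we may suppose that the degrees of the $f_i$ are bounded. Number the base points, and pass to a subsequence along which the matrix of $(f_i)_\bullet$ and the ends of its finite chains do not depend on $i$. We may also suppose that the length of each finite chain either is constant, or is positive and tends to infinity.

By \S\ref{SS:data}, there is an element $g\in W_\infty$ with the same matrix and the same chains of constant length, but with each growing chain replaced by an out-chain and an in-chain. Joining these pairs far out, at suitable points, we obtain elements $g_i$ with the same orbit data as $(f_i)_\bullet$. Thus $\lambda(g)=\lambda$.

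Make the joinings one at a time. For large $i$, all the intermediate elements are loxodromic, since their dynamical degrees also tend to $\lambda$. Moreover $\lambda(g_i)\ne\lambda(g)$. By Lemma \ref{L:join}, no joining increases $\mu$, and at least one decreases it. Hence $\mu(g)\ge k+1$.

It remains to replace $g$ by a map. The birational maps of a given degree form an algebraic variety \cite{BF}. Let $Z$ be a minimal closed subset containing infinitely many of the $f_i$, and discard the other $f_i$. Then $Z$ is irreducible, and each non-empty open subset of it contains all but finitely many $f_i$. For each $n\ge1$, the functions $\deg f^n$ and $\bb(f^n)$ are constant on a non-empty open set $Z_n\subset Z$. (Resolve the base points of the $n$th iterate of the generic member, over a finite extension of $\mathbb{C}(Z)$, and spread the resolution out.) By \eqref{E:farout}, the constant values are $\deg g^n$ and $\bb(g^n)$. Since $\mathbb{C}$ is uncountable, some map $f$ lies in every $Z_n$. It has $\lambda(f)=\lambda$ and $\mu(f)=\mu(g)\ge k+1$.
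\end{proof}

\begin{proposition}\label{P:down}
We have $\Omega_0\subset\Lambda$, and every element of $\Omega_{k+1}$ is a limit point of $\Omega_k$.
\end{proposition}

\begin{proof}
Let $g\in W_\infty$ be loxodromic. Pair off all its out-chains and in-chains, and join them far out, to get elements $g_i$ whose chains are all finite. Without changing the orbit data, we can arrange that $g_i$ fixes $e_p$ for every $p$ not on a chain. Write $g_i$ as an element of some $W_F$ times a permutation. The permutation moves only finitely many points, so $g_i\in W_{F'}$ for a finite set $F'$. Theorem \ref{T:quoted}(b),(c) now gives $\lambda(g)=\lim\lambda(g_i)\in\Lambda$.

Next let $\mu(g)\ge k+1$. This time form $g_i$ by joining, far out, just one out-chain and one in-chain, both with essential orbits. Then $\lambda(g_i)\to\lambda(g)$, and $\lambda(g_i)\ne\lambda(g)$ for large $i$, by Lemma \ref{L:join}(b). Let $q$ be the first point of any other out-chain with an essential orbit. By Lemma \ref{L:orbits}(a), there is an $n>0$ with $(e_q\cdot g^ne_0)^2>R(g)$. Since $R(g_i)\to R(g)$, \eqref{E:farout} shows that the same inequality holds for $g_i$ when $i$ is large. So the orbit of $e_q$ under $g_i$ is essential. Hence $\mu(g_i)\ge k$ for large $i$.
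\end{proof}

Theorem \ref{T:derived} now follows. By induction on $k$, Proposition \ref{P:up} gives $\Lambda^{(k)}\subset\Lambda_k$, and Proposition \ref{P:down} gives $\Omega_k\subset\Lambda^{(k)}$. The inclusion $\Lambda_k\subset\Omega_k$ comes from the homomorphism $f\mapsto f_\bullet$.

\section{The least limit points}\label{S:least}

\subsection{Examples}\label{SS:examples}
We check that $\beta_k\in\Lambda^{(k)}$. For $k\ge2$ the examples are of de Jonqui\`eres type, like those of Bot \cite{Bot}, and we claim no novelty for them.

Let $m\ge1$, and take distinct points $p_0,\dots,p_{2m}$. Put $y=e_0-e_{p_0}$ and $\varepsilon=e_{p_1}+\dots+e_{p_{2m}}$. Let $J$ be the product of the reflections in the $m$ pairwise orthogonal vectors $y-e_{p_{2i-1}}-e_{p_{2i}}$. Then
\[
Jy=y\,,\qquad Je_0=e_0+my-\varepsilon\,,
\]
and $J$ fixes $e_p$ for every $p$ other than $p_0,\dots,p_{2m}$.

First let $\pi$ be a permutation under which $p_0,\dots,p_{2m}$ lie in distinct infinite cycles. For $g=\pi J$, induction gives
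\[
g^ne_0=(m+1)^ne_0-\sum_{r=1}^n(m+1)^{n-r}\pi^r(me_{p_0}+\varepsilon)\,.
\]
Thus $\mu(g)=2m+1$ and $\lambda(g)=m+1=\beta_{2m+1}$.

Now let $\pi$ instead interchange $p_0$ with a new point $p'$, while $p_1,\dots,p_{2m}$ still lie in distinct infinite cycles. Put $y'=e_0-e_{p'}$ and $g=\pi J$. Then $gy=y'$ and $gy'=y+my'-\pi\varepsilon$, so for $n\ge1$
\[
g^ny=F_{n-1}y+F_ny'-\sum_{r=1}^{n-1}F_{n-r}\pi^r\varepsilon\,,
\]
where $F_0=0$, $F_1=1$ and $F_{n+1}=mF_n+F_{n-1}$. Also $g$ fixes $e_0-y-y'$, so $g^ne_0$ differs from $g^ny+g^{n+1}y$ by a constant vector. Thus $\mu(g)=2m$ and $\lambda(g)=\beta_{2m}$.

So $\beta_k\in\Omega_k=\Lambda^{(k)}$ for all $k\ge2$. For $k=1$, the spectral radii of the Coxeter elements of the groups $W_F$ with $|F|\ge10$ are Salem numbers, and they converge to $\beta_1$ as $|F|\to\infty$ \cite{McM}. By Theorem \ref{T:quoted}(c), $\beta_1\in\Lambda^{(1)}$.

\subsection{The $\omega^k$th dynamical degree}

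\begin{theorem}\label{T:least}
Let $k\ge1$.
\begin{itemize}
\item[(a)] The least element of $\Lambda^{(k)}$ is $\beta_k$.
\item[(b)] The set $\Lambda\cap(1,\beta_k)$ has order type $\omega^k$.
\item[(c)] There is a birational map $f$ of $\mathbb{P}^2_{\mathbb{C}}$ with $\mu(f)=k$ and $\lambda(f)=\beta_k$.
\end{itemize}
In particular, an integer $d\ge2$ lies in $\Lambda^{(2d-1)}$ but not in $\Lambda^{(2d)}$, and the dynamical degrees below $d$ have order type $\omega^{2d-1}$.
\end{theorem}

\begin{proof}
By Theorem \ref{T:derived}, every element of $\Lambda^{(k)}$ equals $\lambda(f)$ for some loxodromic $f$ with $\mu(f)\ge k$. By Theorem \ref{T:inequality}, $\lambda(f)\ge\beta_{\mu(f)}\ge\beta_k$. With \S\ref{SS:examples}, this proves (a). It also proves (c), since if $\lambda(f)=\beta_k$ then these inequalities force $\mu(f)=k$.

As $\Lambda$ is closed and well ordered, its increasing enumeration by ordinals is a homeomorphism. The least ordinal that survives $k$ derivations is $\omega^k$. So $\beta_k$ has index $\omega^k$, which is (b).
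\end{proof}

Thus the dynamical degrees with indices $\omega,\omega^2,\dots,\omega^7$ are
\[
1.3247\ldots,\quad\frac{1+\sqrt5}{2},\quad2,\quad1+\sqrt2,\quad3,\quad\frac{3+\sqrt{13}}{2},\quad4\,.
\]
Letting $k\to\infty$ in (b) recovers Bot's theorem that $\Lambda$ has order type $\omega^\omega$. Part (c) shows that the classical bound $\bb(f)\le2\deg f-1$ does not pass to the dynamical invariants: the inequality $\mu(f)\le2\lambda(f)-1$ fails for the extremal maps whenever $k\ge4$ is even.

\section{Comparison with the set of Pisot numbers}\label{S:Pisot}

Let $S$ be the set of all Pisot numbers. We saw in the proof of Theorem \ref{T:inequality} that $\lambda(f)\in S$ when $f$ is loxodromic and $\mu(f)\ne0$. So Theorem \ref{T:derived} gives $\Lambda^{(k+1)}\subset S^{(k)}$ for all $k\ge0$. In particular $\beta_{k+1}\in S^{(k)}$, which for $k\ge1$ is a theorem of Bertin \cite{Be}.

The number $\beta_{k+1}$ is known to be the least element of $S^{(k)}$ when $k=0$, $1$, $2$, by theorems of Siegel \cite{Si}, Dufresnoy and Pisot \cite{DP}, and Grandet-Hugot \cite{GH}. In general Boyd \cite{Boyd} proved that $\min S^{(k)}\ge\sqrt k$. We do not determine $\min S^{(k)}$ for $k\ge3$. Our argument needs two orthogonal families of vectors of square $-1$ in one integral lattice, and a general limit point of Pisot numbers does not come with these. Theorem \ref{T:least} does show that no construction carried out within $\Lambda^{(1)}$ can improve on Bertin's examples.

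\begin{thebibliography}{99}

\bibitem{BK} E. Bedford and K. Kim, \emph{On the degree growth of birational mappings in higher dimension}, J. Geom. Anal. \textbf{14} (2004), 567--596.

\bibitem{Be} M.-J. Bertin, \emph{Ensembles d\'eriv\'es des ensembles $\Sigma_{q,h}$ et de l'ensemble $S$ des PV-nombres}, Bull. Sci. Math. (2) \textbf{104} (1980), 3--17.

\bibitem{BC} J. Blanc and S. Cantat, \emph{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. \textbf{29} (2016), 415--471.

\bibitem{BD} J. Blanc and J. D\'eserti, \emph{Degree growth of birational maps of the plane}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{14} (2015), 507--533.

\bibitem{BF} J. Blanc and J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. (2) \textbf{178} (2013), 1173--1198.

\bibitem{Bot} A. Bot, \emph{The ordinal of dynamical degrees of birational maps of the projective plane}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 117--134.

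\bibitem{Boyd} D. W. Boyd, \emph{On the successive derived sets of the Pisot numbers}, Proc. Amer. Math. Soc. \textbf{73} (1979), 154--156.

\bibitem{Ca} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. (2) \textbf{174} (2011), 299--340.

\bibitem{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem{DP} J. Dufresnoy and Ch. Pisot, \emph{\'Etude de certaines fonctions m\'eromorphes born\'ees sur le cercle unit\'e. Application \`a un ensemble ferm\'e d'entiers alg\'ebriques}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{72} (1955), 69--92.

\bibitem{DM} A. Dvoretzky and Th. Motzkin, \emph{A problem of arrangements}, Duke Math. J. \textbf{14} (1947), 305--313.

\bibitem{GH} M. Grandet-Hugot, \emph{Ensembles ferm\'es d'entiers alg\'ebriques}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{82} (1965), 1--35.

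\bibitem{MS} J. McKee and C. Smyth, \emph{Salem numbers and Pisot numbers via interlacing}, Canad. J. Math. \textbf{64} (2012), 345--367.

\bibitem{McM} C. T. McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{105} (2007), 49--89.

\bibitem{Sa} R. Salem, \emph{Power series with integral coefficients}, Duke Math. J. \textbf{12} (1945), 153--172.

\bibitem{Si} C. L. Siegel, \emph{Algebraic integers whose conjugates lie in the unit circle}, Duke Math. J. \textbf{11} (1944), 597--602.

\bibitem{U} T. Uehara, \emph{Rational surface automorphisms with positive entropy}, Ann. Inst. Fourier (Grenoble) \textbf{66} (2016), 377--432.

\bibitem{X} J. Xie, \emph{Periodic points of birational transformations on projective surfaces}, Duke Math. J. \textbf{164} (2015), 903--932.

\end{thebibliography}

\end{document}
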